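\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem*{thm*}{Theorem}
\newtheorem*{lem*}{Lemma}
\newtheorem*{prop*}{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{remark}
\newtheorem*{rems*}{Remarks}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Sht}{Sht}
\DeclareMathOperator{\LS}{LS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Tr}{Tr}
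\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\coeff}{coeff}
\DeclareMathOperator{\cInd}{c-Ind}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Lis}{\mathrm{Lis}}
\newcommand{\La}{\Lambda}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\mb}{\mathbb}

\title{The global Hartl--Pink curve and the Langlands conjecture for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li-Huerta reformulated the global Langlands conjecture over function fields, with arbitrary ramification, as an isomorphism of two sheaves under categorical local Langlands, and proved it for tori. We prove it for $\GL_n$ with $\ov{\mb Q}_\ell$-coefficients. The only hypothesis is the categorical local conjecture, which is part of the statement. Along the way, we prove unconditionally that, at a fixed level, the compactly supported cohomology of $\GL_n$-shtukas is bounded below independently of the legs.
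\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Let $C$ be a geometrically connected smooth proper curve over $\mb F_q$ with function field $F$, let $Z$ be a finite nonempty set of closed points, and put $U=C\smallsetminus Z$. For a reductive group $G$, Li-Huerta \cite{LH} constructed a stack $\Bun_{G,U}$ of $G$-bundles on the \emph{global Hartl--Pink curve}, together with a map
\[\loc_Z:\Bun_{G,U}\to\Bun_Z:=\prod_{z\in Z}\Bun_{G,F_z}\]
to the stacks of Fargues--Scholze \cite{FS}. The Hecke translates of the single object $\loc_{Z,!}\La$ compute the cohomology of all stacks of shtukas with level at $Z$. He conjectured a description of this object on the Galois side \cite[Conjecture F]{LH}, and he proved it when $G$ is a torus \cite[Theorem G]{LH}.

Our goal is to prove this conjecture for $G=\GL_n$ and $\La=\ov{\mb Q}_\ell$. We fix these choices from now on.

\subsection*{The global conjecture}
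Write $\LS_U$ and $\LS_{F_z}$ for the derived stacks of $\wh G$-valued representations of the Weil groups $W_U$ and $W_{F_z}$, and write
\[\res_Z:\LS_U\to\LS_Z:=\prod_{z\in Z}\LS_{F_z}\]
for restriction. Acting spectrally on the Whittaker sheaf gives a functor with right adjoint
\[c_\psi:D(\Bun_Z,\La)\to\QCoh(\LS_Z).\]
The \emph{categorical local conjecture} \cite[Conjecture X.3.5]{FS}, taken at all $z$ in $Z$, says that $c_\psi$ identifies compact objects with coherent complexes of quasicompact support. It then extends to an equivalence $\mb L_\psi:D(\Bun_Z,\La)\cong\IndCoh(\LS_Z)$. Write $\mb T$ for the tensor product of the spherical Hecke algebras at the closed points of $U$.

\begin{thmA}
Assume the categorical local conjecture for $\GL_n$ at the places in $Z$. Then there is an isomorphism of $\mb T$-modules in $\IndCoh(\LS_Z)$
\[\mb L_\psi(\loc_{Z,!}\La)\cong\res_{Z,*}(\omega_{\LS_U}).\]
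In other words, \cite[Conjecture F]{LH} holds for $\GL_n$ with $\ov{\mb Q}_\ell$-coefficients.
\end{thmA}

There is no condition on $n$, the curve, the characteristic, or the ramification. The theorem covers all Newton strata and all parameters, including reducible and non-tempered ones.

\subsection*{Relation with shtukas}
By \cite[Proposition 6.12]{LH}, Theorem A gives the following form of a conjecture of Zhu \cite{Zhu}. Write $\mc S_V$ for the Satake sheaf of a representation $V$ of $\wh G^I$, normalized to be perverse on fibers. We also write $V$ for the associated vector bundle on $\LS_U$.

\begin{corB}
Keep the hypothesis of Theorem A. Let $I=\coprod_zI_z$, and let $K\subseteq\prod_zG(F_z)$ be a product of compact open subgroups. Then
\[\Gamma_c(\Sht^I_{V,K},\mc S_V)\cong\Gamma\big(\LS_U,V\otimes\res_Z^!\,\mb D\,\mb L_\psi(i_{1,!}\cInd_K\La)\big)\]
compatibly with $\mb T$ and $\prod_zW_{F_z}^{I_z}$, where $\mb D$ is Grothendieck--Serre duality.
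\end{corB}

We deduce Theorem A from two results that do not assume the local conjecture. The first is a vanishing theorem. Although $\dim\Sht^I_{V,K}$ grows with $V$, the range of negative degrees that carry cohomology does not.

\begin{thmC}\hfill
\begin{enumerate}[1)]
\item For every level $K$, there is an integer $c$ such that $H^i_c(\Sht^I_{V,K},\mc S_V)=0$ for all $i<-c$, all $I$ and $V$, and all geometric fibers over $U^I$.
\item For every compact object $B$ of $D(\Bun_Z,\La)$, there is an integer $c$ such that $\Hom(B,T_V\loc_{Z,!}\La)$ lies in $D^{\geq-c}(\La)$ for all representations $V$ of $\wh G^Z$.
\end{enumerate}
\end{thmC}

The second determines the part of $\loc_{Z,!}\La$ that Whittaker models can see.

\begin{thmD}
There is an isomorphism $c_\psi(\loc_{Z,!}\La)\cong\res_{Z,*}(\omega_{\LS_U})$ of $\mb T$-modules in $\QCoh(\LS_Z)$.
\end{thmD}

\begin{rems*}\hfill
\begin{enumerate}[1)]
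\item The functor $c_\psi$ has a large kernel, so Theorem D alone does not determine $\loc_{Z,!}\La$ or the cohomology in Corollary B. Theorem C controls the difference.
\item When $Z$ is empty, the conjecture for $\GL_n$ is a theorem of Gaitsgory--Raskin \cite{GR25}; see \cite[\S1]{Gai}. With ramification, the part of the cuspidal cohomology of shtukas attached to an irreducible parameter was computed by L.~Lafforgue \cite{Laf02} for Drinfeld shtukas and by V.~Lafforgue--Zhu \cite{LZ} in general.
\item We do not treat other groups, nor integral or torsion coefficients. Characteristic zero is used to split off symmetric powers and to apply the decomposition theorem.
\end{enumerate}
\end{rems*}

\subsection*{Proof sketches}
For Theorem D, we replace the Whittaker condition at $Z$ with the compact approximations of Howe and Rodier \cite{Rod}, whose geometric form was studied by Beraldo \cite{Ber13} and Raskin \cite{Ras}. At this level, we show that every Hecke eigenobject is a multiple of one standard eigenobject. This is a ramified version of the mirabolic method of Drinfeld, Laumon, Frenkel--Gaitsgory--Vilonen \cite{FGV02}, and Beraldo \cite{Ber14}. Hence Beilinson's spectral projector is an external product, and its trace of Frobenius can be read off. Our formula for the projector is modeled on Lysenko's Rankin--Selberg method \cite{Lys}.

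For Theorem C, Artin vanishing gives a bound over any bounded family of bundles. We move a very unstable bundle into a fixed family along a minimal gallery at an auxiliary point. The loss in degree is bounded because Lusztig's $a$-function is bounded. To reach all Newton strata, we use the description of the Fargues--Scholze charts due to Gleason--Ivanov--Zillinger \cite{GIZ}; compare \cite{GHILZ}.

Finally, the two sides of Theorem A differ by an infinitely connective object, and Theorem C forces it to vanish. Gaitsgory--Raskin \cite{GR24} similarly use a lower bound to pass from $\QCoh$ to $\IndCoh$.

\subsection*{Outline}
In \S\ref{s:param}, we convert the cohomology of shtukas into a sheaf on $\LS_U$. In \S\ref{s:eigen}, we study eigenobjects, and in \S\ref{s:whit} we prove Theorem D. In \S\ref{s:bound}, we prove Theorem C. In \S\ref{s:end}, we prove Theorem A.

\subsection*{Notation}
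We keep the conventions of \cite[\S5, \S6]{LH}; in particular $\ell\geq3$. Put $A=\loc_{Z,!}\La$, $F_Z=\prod_zF_z$ and $\ov U=U_{\ov{\mb F}_q}$. Write $i_1$ for the inclusion of the trivial stratum of $\Bun_Z$. For a scheme $Y$ of finite type, $D(Y)$ is the category of ind-constructible $\La$-sheaves, and we extend this to stacks by smooth descent. All functors are derived. We identify $\wh G$ with $\GL_n$ so that the standard representation $\St$ corresponds to upper modifications of length one. Write ${}^\tau E$ for the Frobenius pullback of a family of bundles $E$.

\section{Sheaves on stacks of parameters}\label{s:param}
In this section, we recover a sheaf on a stack of parameters from the cohomology of its twists by tautological bundles. We then apply this to shtukas.

\subsection{}\label{ss:iso}
Write $\Lis$ for $\mathrm{Ind}\,D_{\mathrm{lis}}(\ov U)$, write $\mc W$ for its category of Frobenius-equivariant objects, and write $\mc W_z$ for the derived category of representations of the Weil--Deligne group of $F_z$. Let $\mc T$ be one of these. It is compactly generated and has a fiber functor $a\mapsto a_u$; in the first two cases, $u$ is a fixed point of $U(\ov{\mb F}_q)$. The unit $D(\La)\to\mc T$ has a left adjoint $h$, given by homology. For $\Lis$, we have $h(a)=\Gamma_c(\ov U,a\otimes\omega_{\ov U})$.

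Let $\mc Q$ be a presentably symmetric monoidal $\La$-linear category. A \emph{rank $n$ object} of $\mc T\otimes\mc Q$ is a symmetric monoidal functor from $\Rep\wh G$, which we denote by its value on $\St$. For two such objects $a$ and $b$, the algebra $\Sym h(a\otimes b^\vee)$ in $\mc Q$ classifies maps $a\to b$. Such a map is invertible exactly when its determinant at $u$ is. So isomorphisms are classified by the localization
\begin{equation}\label{eq:iso}\tag{$\dagger$}
\Iso_{\mc T}(a,b)=\bigoplus_{d\in\mb Z}\varinjlim_k\ \Sym^{d+nk}h(a\otimes b^\vee)\otimes(\det a_u^\vee\otimes\det b_u)^{\otimes k}.
\end{equation}

\subsection{}\label{ss:stacks}
The stacks $\LS_U$ and $\LS_{F_z}$ classify rank $n$ objects of $\mc W$ and $\mc W_z$ whose fibers are vector bundles; see \cite[\S3]{Zhu} and \cite[\S24]{AGKRRV20}. Write $\mc V$ for the universal object. Both stacks are disjoint unions of quotients by $\wh G$ of quasismooth derived affine schemes, and $\LS_{F_z}$ is classical \cite[6.1, 6.6]{LH}. For a connected component $\mf c$ of $\LS_Z$, put $X_{\mf c}=\res_Z^{-1}(\mf c)$.

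\begin{lem*}
The semisimple points of $X_{\mf c}$ form finitely many families $\bigoplus_ix_i\otimes t_i^{\deg}$, where the $x_i$ are irreducible and the $t_i$ run over $\La^\times$. In particular, $X_{\mf c}$ is quasicompact. Moreover, $\omega_{X_{\mf c}}\cong\mc O_{X_{\mf c}}$.
\end{lem*}
\begin{proof}
Swan conductors are constant on $\mf c$. By Deligne's theorem \cite[Theorem 2.1]{EK}, there are finitely many irreducible representations of $W_U$ of bounded rank and Swan conductors, up to twist. This proves the first two claims.

The tangent complex is the fiber of the endomorphism $\Frob-1$ of the perfect complex $\Gamma(\ov U,\mc V\otimes\mc V^\vee)[1]$. So it has rank zero and trivial determinant. On the classical truncation of a quasismooth stack, $\omega$ is the determinant of the cotangent complex shifted by its rank \cite[\S3]{HL}. The resulting trivialization lifts to $X_{\mf c}$ because $\Gamma(X_{\mf c},-)$ is $t$-exact.
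\end{proof}

\subsection{}\label{ss:systems}
A \emph{system} is a family of functors $\mc H_I:\Rep\wh G^I\to\mc T^{\otimes I}$, natural in the finite set $I$. Write $\mc A_{\mc T}$ for the universal $\mc Q$ such that $\mc T\otimes\mc Q$ contains a rank $n$ object $\St$. Systems are the same as colimit-preserving functors $\mc A_{\mc T}\to D(\La)$ \cite[\S8.2]{AGKRRV20}. A \emph{weak isomorphism} of systems is a family of isomorphisms $\mc H_I(V)\cong\mc H'_I(V)$ that is natural in $I$ and $V$ on homotopy categories.

Let $Y$ be a finite union of components of $\LS_U$ or $\LS_{F_z}$. Then $\mc V$ defines a functor $\Loc:\mc A_{\mc T}\to\QCoh(Y)$, and every $\mc G$ in $\QCoh(Y)$ defines the system $\mc H^{\mc G}=\Gamma(Y,\Loc(-)\otimes\mc G)$. By taking tensor products over $z$, everything here also applies to $Y\subseteq\LS_Z$.

\begin{lem*}\hfill
\begin{enumerate}[1)]
\item The functor $\mc G\mapsto\mc H^{\mc G}$ is fully faithful and $t$-exact.
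\item If $\mc H^{\mc G}$ and $\mc H^{\mc G'}$ are weakly isomorphic, then $\mc G\cong\mc G'$. The same holds for $\mb T$-modules.
\end{enumerate}
\end{lem*}
\begin{proof}
Consider $R=\Iso_{\mc T}(\St,\mc V)$ in $\mc A_{\mc T}\otimes\QCoh(Y)$. By the universal properties, $R$-modules form the category $\QCoh(Y)$. Hence the right adjoint of $\Loc$ sends $\mc G$ to $(\mathrm{id}\otimes\Gamma)(R\otimes\mc G)$. Also, $(\Loc\otimes\mathrm{id})(R)$ is the pushforward of $\mc O_Y$ along the diagonal. It follows that this right adjoint is fully faithful and that
\[\mc G\cong(\mc H^{\mc G}\otimes\mathrm{id})(R).\]
Since $\QCoh(Y)$ is self-dual and $\Gamma(Y,-)$ is $t$-exact, we get part 1).

For part 2), insert \eqref{eq:iso} into the last display. Up to a line bundle, the term with $e=d+nk$ is obtained from $\mc H^{\mc G}_{\{0,\dots,e\}}(\det^{-k}\boxtimes\St^{\boxtimes e})$ by taking the fiber at the leg $0$, applying $h(-\otimes\mc V^\vee)$ at the other legs, and taking the image of the symmetrizing idempotent. The transition maps come from fusion and the map $\det\to\St^{\otimes n}$. So a weak isomorphism gives a homotopy commutative ladder of isomorphisms between the two sequences. Their colimits are therefore isomorphic.
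\end{proof}

\subsection{}\label{ss:shtukas}
Write $\mc H_I(V)$ for the compactly supported cohomology of $(\Sht^I_{V,\infty Z},\mc S_V)$ relative to $\ov U^I$. It is bounded, and it has commuting actions of $G(F_Z)$ and $\mb T$. By Xue's theorem \cite{Xue}, it lies in $\Lis^{\otimes I}$; see \cite[Remark 5.7]{LH}.

The partial Frobenii make $\mc H$ a system for $\mc W$. On derived categories, this is indicated in \cite{AGKRRV21} and announced by Eteve--Gaitsgory--Genestier--Lafforgue \cite[5.6]{LH}, so we include a construction. Let $\mc P_I$ be the poset of nonempty chains $c\subseteq\mb Z^I$ that are stable under adding $\pm\mathbf1$, where $\mathbf1=(1,\dots,1)$. It is the face poset of the standard triangulation of $\mb R^I/\mb R\mathbf1$, so it is contractible. Let $\Sht^c$ be the perfect stack of legs $(x_i)$ and bundles $(E_a)_{a\in c}$ with level structure, together with
\begin{enumerate}[i)]
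\item for consecutive $a<a'$, a modification $E_a\dashrightarrow E_{a'}$ at the points $\Frob^{a_i}(x_i)$ with $a_i<a'_i$,
\item compatible identifications $E_{a+\mathbf1}={}^\tau E_a$.
\end{enumerate}
These are the iterated stacks of \cite{Laf18}. Translation by $\mb Z^I$ acts on the diagram $(\Sht^c)_c$ and covers the partial Frobenii. Forgetting bundles carries Satake sheaves to Satake sheaves. A map $I\to J$ induces $\mc P_J\to\mc P_I$, compatibly with fusion. Since Satake sheaves are perverse relative to $U^I$, these compatibilities involve no higher homotopies. Now push forward to $U^I$ and take the colimit over $\mc P_I$.

We use \cite[Theorem E]{LH} in the following form. After restricting the legs in $I_z$ to $\mc W_z$, there is a weak isomorphism of systems
\begin{equation}\label{eq:E}\tag{$\ddagger$}
\mc H_I(V)\cong i_1^*T_VA,
\end{equation}
compatible with $G(F_Z)$ and with the $\mb T$-module structures.

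\subsection{}\label{ss:drinfeld}
Recall that $D(\Bun_Z,\La)$ decomposes according to the components $\mf c$, and that $T_V$ respects this decomposition. Each Bernstein block of $G(F_Z)$ belongs to one $\mf c$. Each $\mf c$ has finitely many blocks, by compatibility with the usual local Langlands correspondence \cite[Theorem IX.7.4]{FS}.

\begin{prop*}
Let $\chi$ be a smooth character of a compact open subgroup $K$ of $G(F_Z)$. Then the $\chi$-isotypic part $\mc H^{K,\chi}$ equals $\mc H^{\mc D}$ for some $\mc D$ in $\QCoh(\LS_U)$ supported on finitely many $X_{\mf c}$. The part belonging to the blocks of $\mf c$ corresponds to $\mc D|_{X_{\mf c}}$.
\end{prop*}
\begin{proof}
Each cohomology group of $\mc H^{K,\chi}$ is a system of honest representations. By Drinfeld's construction \cite[\S6]{LZ}, its value on the regular representation of $\wh G$ is a quasicoherent sheaf on $\LS_U$ that gives back the system. By \eqref{eq:E}, the part belonging to the blocks of $\mf c$ is supported on $X_{\mf c}$. Only finitely many blocks have vectors fixed by $\ker\chi$, so all these sheaves live on one quasicompact $Y$.

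By Lemma \ref{ss:systems}.1), the bounded truncations of $\mc H^{K,\chi}$ come from $\QCoh(Y)$, compatibly. Since $\QCoh(Y)$ is left and right complete and each $\mc H_I(V)$ is bounded, so does $\mc H^{K,\chi}$.
\end{proof}

\section{Hecke eigenobjects at Howe level}\label{s:eigen}
In this section, we introduce compact approximations to the Whittaker condition at $Z$. We prove that, at such a level, every Hecke eigenobject is determined by one costalk.

\subsection{}\label{ss:howe}
Fix uniformizers $\varpi=(\varpi_z)_z$, and write $LG$ for the loop group at $Z$. Write $N$ for the upper unipotent subgroup of $G$, and $P$ for the stabilizer of the vector $e_1$. Put $v_m(h)=m(1-2h)$. Let $K_m\subseteq LG$ be the group of $g$ such that each $(g-1)_{ij}$ has valuation at least $v_m(j-i)$, and put $P_m=K_m\cap LP$. The formula
\[\chi(g)=\sum_i\mathrm{Res}_Z(g_{i,i+1}\,d\varpi)\]
defines homomorphisms from $K_m$ and $LN$ to $\mb G_a$. Fix a nontrivial character of $\mb F_q$. We also write $\chi$ for the resulting characters of $\mb F_q$-points and for the resulting Artin--Schreier sheaves. All generic characters of $N(F_Z)$ are conjugate, so we may assume that $\psi=\chi$.

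The following lemma is a variant of the mirabolic averaging of \cite{Ber13}.
\begin{lem*}
Let $m\geq6n$. For a stack $Y$ with an action of $LP$, averaging is an equivalence $D(Y)^{P_m,\chi}\cong D(Y)^{P_{m+1},\chi}$. For a smooth representation $\pi$ of $P(F_Z)$, averaging is an isomorphism $\pi^{P_m,\chi}\cong\pi^{P_{m+1},\chi}$.
\end{lem*}
\begin{proof}
Write $P_m=1+\mf p$ and $P_{m+1}=1+\mf p'$, and put $\mf p^0=\mf p\cap\mf p'$. We have $|v_{m+1}(h)-v_m(h)|<2n$ for $|h|<n$, and $v_m(h)+v_m(h')=v_m(h+h')+m$. So a product of two elements of $\mf p+\mf p'$ lies in $\mf p^0$, and a product of three has integral superdiagonal. Therefore $1+\mf p+\mf p'$ is an extension of the vector group $\mf p/\mf p^0\oplus\mf p'/\mf p^0$ by $1+\mf p^0$. It preserves $\chi|_{1+\mf p^0}$, and the commutator pairing is
\[(y,x)\mapsto\mathrm{Res}_Z\,\mathrm{tr}(f[y,x])\,d\varpi,\qquad f=\sum_iE_{i+1,i}.\]

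For $h\geq1$ and $1\leq i,j\leq n-h$, the entries $E_{i,i+h}$ of $\mf p'/\mf p^0$ and the entries $E_{j+h,j+1}$ of $\mf p/\mf p^0$ range over spaces that are dual under the residue pairing. These are all the entries. Moreover,
\[\mathrm{tr}(f[E_{i,i+h},E_{j+h,j+1}])=\delta_{i,j}-\delta_{i,j+1}\]
is an invertible matrix. So the pairing is perfect, and $P_m$ and $P_{m+1}$ give complementary Lagrangians in a Heisenberg group. Averaging between them is the Fourier--Deligne transform, respectively the finite Fourier transform.
\end{proof}

\subsection{}\label{ss:rodier}
Let $\pi$ be a smooth representation of $G(F_Z)$. The group $K_m$ is the product of $K_m\cap LN$ and its lower triangular part. As $m$ grows, the first factor exhausts $LN$ and the second shrinks to $1$. So the averaging map $\pi^{K_m,\chi}\to\pi^{K_{m+1},\chi}$ is averaging over $K_{m+1}\cap N(F_Z)$, and
\[\varinjlim_m\pi^{K_m,\chi}=\pi_{N(F_Z),\chi},\]
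as in \cite{Rod}. By Lemma \ref{ss:howe}, the transition maps are injective for $m\geq6n$.

Taking $\pi=C_c^\infty(G(F_Z))$ writes $W=\cInd_{N(F_Z)}^{G(F_Z)}\chi$ as the increasing union of the $\cInd_{K_m}^{G(F_Z)}\chi$. Each block of $W$ is finitely generated \cite{BH}. Hence the summand $W_{\mf c}$ is compact, and for $m$ large
\begin{equation}\label{eq:W}\tag{$\star$}
\Hom(W_{\mf c},\pi)=(\pi_{\mf c})^{K_m,\chi}\quad\text{for all }\pi.
\end{equation}
In particular, $c_\psi$ preserves colimits.

\subsection{}\label{ss:bundles}
For the rest of this section, we work over $\ov{\mb F}_q$ and assume $m\geq6n$. Let $\mc B^\infty$ classify rank $n$ bundles on $\ov U$ trivialized on the punctured formal disks at $Z$, and put $\mc B=\mc B^\infty/K_m$. Conjugation by $\mathrm{diag}(1,\varpi^{2m},\varpi^{4m},\dots)$ identifies $K_m$ with a principal congruence subgroup. So $\mc B$ is the stack of bundles on $C$ trivialized along $mZ$, and in these coordinates
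\[\chi(1+a)=\mathrm{Res}_Z\,\mathrm{tr}(fa)\,\varpi^{-2m}d\varpi.\]
For an algebraic stack $S$, put $\mc C(S)=D(\mc B^\infty\times S)^{K_m,\chi}$. We view its objects as twisted sheaves on $\mc B\times S$.

Let $\mc B'^\infty\subseteq\mc B^\infty$ be the locus where $e_1$ extends to a section over $\ov U$. It has an action of $LP$. The quotient $\mc B'=\mc B'^\infty/P_m$ classifies $E$ in $\mc B$ with a section $s\equiv e_1\bmod mZ$. Define $\mc C'(S)$ likewise, and write $\pi:\mc B'\to\mc B$ for the projection.

Put $\mc L=\Omega_C(2mZ)$, trivialized along $mZ$ by $\varpi^{-2m}d\varpi$. For divisors $0\leq D_1\leq\dots\leq D_n$ on $\ov U$, put
\[J(D_\bullet)=\bigoplus_i\mc L^{1-i}(D_i),\]
with the section $1$ of the first summand. The point $J=J(0)$ comes from a point of $\mc B'^\infty(\mb F_q)$ that does not depend on $m$. We normalize degrees so that $\deg J=0$. Write $\delta'$ and $\delta=\pi_!\delta'$ for the twisted sheaves obtained by $!$-pushforward from this point.

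\subsection{}\label{ss:support}
Call a geometric point of $\mc B'$ \emph{relevant} if $\chi$ vanishes on its automorphism group. Twisted sheaves have zero stalks at all other points.

\begin{lem*}
Let $d\geq0$ and $m\geq d+2$. The relevant points of $\mc B'$ of degree $d$ are the $J(D_\bullet)$ with $\sum_i\deg D_i=d$, and these are pairwise distinct.
\end{lem*}
\begin{proof}
Let $E_1$ be the saturation of $s$. Then $\Aut(E,s)=1+H^0((E/E_1)^\vee\otimes E(-mZ))$. By Serre duality, $\chi$ vanishes on this group if and only if there is a map
\[\theta:E\to(E/E_1)\otimes\mc L\quad\text{with }\theta\equiv f\bmod mZ.\]
Such a map exists for $J(D_\bullet)$.

Conversely, given $\theta$, let $E_{i+1}/E_1$ be the saturation of $\theta(E_i)\otimes\mc L^{-1}$. This defines a full flag, which is standard along $mZ$. The induced maps $\mathrm{gr}_i\to\mathrm{gr}_{i+1}\otimes\mc L$ are $1$ along $mZ$, so $\mathrm{gr}_i=\mc L^{1-i}(D_i)$ with $0\leq D_1\leq\dots\leq D_n$. For $i<j$, the line bundle $\mc L^{j-i}(D_i-D_j-mZ)$ has degree greater than $\deg\Omega_C$. So its $H^1$ vanishes, and the flag splits compatibly with the level structure.

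Since $\deg\mc L>2d$, this flag is the Harder--Narasimhan filtration. Finally, a rational function that is $1$ along $mZ$ and has at most $d$ poles is constant. So the $D_i$ are determined.
\end{proof}

\subsection{}\label{ss:localization}
Write $H$ for the Hecke functor of $\St$. It also makes sense on $\mc B'$, because a section of $E$ is a section of every upper modification of $E$. On both stacks, it is a smooth pullback followed by a proper pushforward. Write $p$ for the projection that forgets $\ov U^d$, and define
\[\Phi_d:D(\ov U^d\times S)^{\mf S_d}\to\mc C(S),\qquad\mc G\mapsto p_!(H^d\delta\otimes\mc G)_{\mf S_d}.\]
Write $\Phi_d^R$ for its right adjoint.

\begin{prop*}
The counit $\Phi_d\Phi_d^R\to\mathrm{id}$ is an isomorphism over the open substack where $\deg E=d$ and $H^1(E(-mZ))=0$.
\end{prop*}
\begin{proof}
We may assume that $S$ is a scheme of finite type. Define $\Phi'_d$ in the same way from $\delta'$, so that $\Phi_d=\pi_!\Phi'_d$. Over the given open substack, $\pi$ is a bundle of affine spaces, so $\pi_!\pi^!\to\mathrm{id}$ is invertible there. It therefore suffices to prove that the counit of $\Phi'_d$ is invertible on the degree $d$ part of $\mc C'(S)$.

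By Lemma \ref{ss:support}, the degree zero part of $\mc C'(\mathrm{pt})$ is $D(\La)$, generated by $\delta'$. Hence the equivalences of Lemma \ref{ss:howe} preserve $\delta'$ up to shift. They also commute with $H$. So we may increase $m$ and assume that $m\geq d+2$.

Let $\Pic_{mZ}$ be the Picard scheme with level $mZ$, and map $\mc B'$ to it by $E\mapsto\det E\otimes\det J^{-1}$. Since $d<\deg mZ$, the map $\Sym^d\ov U\to\Pic_{mZ}$ is a closed embedding. So $p$ is finite on the support of $H^d\delta'$. Also, $H^d\delta'$ is universally locally acyclic over $\ov U^d$. Thus $\Phi'_d$ commutes with $!$-pullback to closed points of $\Pic_{mZ}\times S$. So does its right adjoint, because $\Phi'_d$ commutes with pushforward from such points. Both functors preserve colimits and constructibility, so we may check the claim on the fiber over a closed point. By Lemma \ref{ss:support}, we only need the points coming from an effective divisor $D=\sum_xd_xx$ on $\ov U$.

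The relevant points of this fiber are the $J(D_\bullet)$ with $\sum_iD_i=D$. We write them as $J^\lambda$, where $\lambda=(\lambda_x)_x$ and $\lambda_x$ is a partition of $d_x$ with at most $n$ parts. Let $\delta'_\lambda$ be the translate of $\delta'$ by the irreducible representations $V_{\lambda_x}$ at the points $x$. Its stalk at $J^\mu$ is an integral over the subsheaves $E\subseteq J^\mu$ with $(E,s)\cong J$. By the last paragraph of the proof of Lemma \ref{ss:support}, such an $E$ has $\mathrm{gr}_i=\mc L^{1-i}$ for the induced flag. By the splitting in that proof, the converse holds. So these $E$ are the points of the Schubert variety that lie in the orbit of $J$ under the loop groups of $N$ at the points $x$. By the residue theorem, $\chi$ becomes the inverse of the standard Whittaker character on this orbit.

The geometric Casselman--Shalika formula \cite[Theorem 1]{FGV01} says that this integral vanishes for $\mu\neq\lambda$ and is one-dimensional for $\mu=\lambda$. Hence $\delta'_\lambda$ is the $!$-extension of a rank one object at $J^\lambda$. The same holds for its Verdier dual, so it is also the $*$-extension. Therefore the category on the fiber is $\prod_\lambda D(\La)$, with generators $\delta'_\lambda$.

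On the fiber, the source of $\Phi'_d$ is the derived category of representations of $\prod_x\mf S_{d_x}$. By Schur--Weyl duality, $\Phi'_d$ sends the Specht module of $\lambda$ to $\delta'_\lambda$ if every $\lambda_x$ has at most $n$ parts, and to zero otherwise. So $\Phi'_d$ is the projection onto a direct factor, and its counit is invertible.
\end{proof}

\subsection{}\label{ss:projector}
Write $\mc A$ for the unital symmetric monoidal category $\Rep(\wh G)_{\mathrm{Ran}}$ of $\ov U$, formed from the categories $\Rep(\wh G^I)\otimes D(\ov U^I)$ as in \cite[\S11]{AGKRRV20}. It acts on $\mc C(S)$, with $V\otimes\mc G$ acting by $p_!(H_V(-)\otimes\mc G)$.

Let $\sigma$ be a rank $n$ object of $\Lis\otimes\mc Q$, where $\mc Q$ is $D(\La)$ or $\QCoh(X_{\mf c})$. Put $\mf h_\sigma=\St\otimes(\sigma^\vee\otimes\omega_{\ov U})$ in $\mc A\otimes\mc Q$. Let $R_\sigma$ be the commutative algebra obtained from $\Sym\mf h_\sigma$ by inverting the determinant at $u$, as in \eqref{eq:iso}. For an $R_\sigma$-module $\mc F$ in $\mc C(S)\otimes\mc Q$, the action of $\mf h_\sigma$ is adjoint to a map $H\mc F\to\mc F\boxtimes\sigma$.

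\begin{lem*}
This map is an isomorphism. Consequently, $R_{\sigma'}\mc F\cong\Iso_{\Lis}(\sigma,\sigma')\otimes\mc F$ for every $\sigma'$.
\end{lem*}
\begin{proof}
By Cramer's rule, it suffices to treat the determinant $\gamma:H_{\det}\mc F\to\mc F\boxtimes\det\sigma$, which is invertible at $u$. At a point $x$, the functor $H_{\det}$ is translation by $\mc O(x)$.

For $k$ large, let $\Theta\subseteq\ov U^k$ be the locus where $\sum_ix_i$ and $ku$ agree in $\Pic_{mZ}$. It is finite flat over an affine space, with a single point over $ku$, so it is connected. By Riemann--Roch, it surjects onto the first factor $\ov U$. Over $\Theta$, the source and target of $\gamma_{x_1}\cdots\gamma_{x_k}$ are external products with ind-lisse sheaves. This map is invertible at $(u,\dots,u)$, hence everywhere. The $\gamma_{x_i}$ commute, so $\gamma_{x_1}$ is invertible. Thus $\gamma$ is invertible.

It follows that the natural map $\mf h_{\sigma'}\otimes R_\sigma\to h(\sigma\otimes\sigma'^\vee)\otimes R_\sigma$ acts invertibly on all $R_\sigma$-modules in $\mc C(S)\otimes\mc Q$. Take symmetric algebras and localize to get the second claim.
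\end{proof}

\subsection{}\label{ss:multone}
Write $\coeff:\mc C(S)\to D(S)$ for the right adjoint of $\delta\boxtimes-$. It is the $!$-pullback to $J\times S$, so it preserves colimits. Put $\mc E_\sigma=R_\sigma\delta$.

\begin{thm*}
For every $R_\sigma$-module $\mc F$ in $\mc C(S)\otimes\mc Q$, the natural map $\mc E_\sigma\boxtimes\coeff(\mc F)\to\mc F$ is an isomorphism.
\end{thm*}
\begin{proof}
Consider the action map
\[\alpha_d:\Sym^d(\mf h_\sigma)\delta\boxtimes\coeff(\mc F)=\Phi_d\big((\sigma^\vee\otimes\omega_{\ov U})^{\boxtimes d}\boxtimes\coeff(\mc F)\big)\to\mc F.\]
We have $\Phi_d^R\mc F=\coeff(H_{\St^\vee}^d\,p^!\mc F)$. The adjoint of $\alpha_d$ is obtained by applying $\coeff$ to the transpose of $H^d\mc F\to\mc F\boxtimes\sigma^{\boxtimes d}$, so it is invertible by Lemma \ref{ss:projector}. Hence $\alpha_d$ is isomorphic to the counit in Proposition \ref{ss:localization}.

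On the degree $d$ component, the map of the theorem is the colimit over $k$ of the translates of $\alpha_{d+nk}$ by $\mc O(-ku)$. The $k$-th map is invertible where $H^1(E(ku-mZ))=0$. These open substacks increase and exhaust the component.
\end{proof}

\section{The Whittaker part}\label{s:whit}
In this section, we take the trace of Frobenius in Theorem \ref{ss:multone} and deduce Theorem D. Fix a component $\mf c$, put $Y=X_{\mf c}$, and let $\sigma$ be the restriction of $\mc V$ to $\ov U$. Let $\mc D$ be the sheaf that Proposition \ref{ss:drinfeld} attaches to $(K_m,\chi)$.

\subsection{}\label{ss:trace}
A \emph{kernel} is a sheaf on $\mc B\times\mc B$ twisted by $\chi$ on the first factor and by $\chi^{-1}$ on the second. Kernels form a full subcategory of $\mc C(\mc B^\infty/\ker\chi)$, and $\mc A$ acts on them from both sides. Write $\Delta$ for the kernel of the identity. Write $\Tr$ for $\Gamma_c$ of the restriction to the graph of Frobenius, where the two twists cancel. Write $\langle-,-\rangle$ for $\Gamma_c(\mc B,-\otimes-)$. Base change and Lang's theorem give
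\[\mc H^{K_m,\chi}_I(V)=\Tr(H_V\Delta).\]
The partial Frobenius at a leg moves the corresponding Hecke functor from one side of the kernel to the other.

Put $\mc E^\flat=\coeff(R_\sigma\Delta)$, which is a right $R_\sigma$-module. Theorem \ref{ss:multone} gives an isomorphism of bimodules
\begin{equation}\label{eq:split}\tag{$\star\star$}
\mc E_\sigma\boxtimes\mc E^\flat\cong R_\sigma\Delta.
\end{equation}
Put $\mathsf B=\langle\delta,\mc E^\flat\rangle$ in $\QCoh(Y)$.

\begin{prop*}
We have $\mc D|_Y\cong\mathsf B$.
\end{prop*}
\begin{proof}
Put $\mathsf O=\Iso_{\Lis}(\sigma,\Frob^*\sigma)$. Its relative spectrum over $Y$ classifies Weil structures on $\sigma$. Equivalently, it classifies pairs $(x,y)$ in $\LS_U\times Y$ with an isomorphism $x|_{\ov U}\cong y|_{\ov U}$. We compute $M=\Tr(R_\sigma\Delta)$ in two ways.

First, $M$ is the value of the system $\mc H^{\mc D}$ on $R_\sigma$. By \eqref{eq:iso}, it is therefore obtained by pulling $\mc D$ back to $\Spec_Y\mathsf O$ along $x$ and pushing forward along $y$. So $M$ is an $\mathsf O$-module, and restricting to the diagonal gives
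\[\mc D|_Y=M\otimes_{\mathsf O}\mc O_Y.\]
The action of the generators $h(\sigma\otimes\Frob^*\sigma^\vee)$ of $\mathsf O$ is adjoint to a map $\vartheta:\sigma\otimes M\to\Frob^*\sigma\otimes M$. By construction, $\vartheta$ is the partial Frobenius on $\Tr(HR_\sigma\Delta)\cong\sigma\otimes M$.

Second, $\delta$ is Frobenius-invariant. So \eqref{eq:split} and Lemma \ref{ss:projector}, applied to the right action, give
\[M\cong\langle\Frob^*\mc E_\sigma,\mc E^\flat\rangle=\langle R_{\Frob^*\sigma}\delta,\mc E^\flat\rangle=\langle\delta,\mc E^\flat R_{\Frob^*\sigma}\rangle\cong\mathsf O\otimes\mathsf B.\]
Since \eqref{eq:split} respects both module structures, $\vartheta$ becomes the composite
\[\sigma\otimes M\cong\langle\Frob^*\mc E_\sigma,\mc E^\flat H\rangle=\langle H\Frob^*\mc E_\sigma,\mc E^\flat\rangle\cong\Frob^*\sigma\otimes M.\]
This is the universal isomorphism over $\mathsf O$, tensored with $\mathsf B$.

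Thus the isomorphism $\mathsf O\otimes\mathsf B\cong M$ commutes up to homotopy with the generators of $\mathsf O$. Restrict it to $\mathsf B$ and extend $\mathsf O$-linearly. The new map agrees with the old one on each $\Sym^d\otimes\mathsf B$, because symmetric powers are retracts of tensor powers. As the determinant acts invertibly, the two maps agree on cohomology sheaves. Hence $M\cong\mathsf O\otimes\mathsf B$ as $\mathsf O$-modules.
\end{proof}

\subsection{}\label{ss:nonzero}
We need one input from automorphic forms. We have
\[\Gamma(\LS_U,\mc D)=C_c^\infty\big(G(F)\backslash G(\mb A)/G(\mb O_U)\big)^{K_m,\chi},\]
which lies in degree zero. By V.~Lafforgue's $S=T$ theorem \cite[\S6]{Laf18}, the Hecke operator of $V$ at a point $v$ of $U$ acts on it as the function $x\mapsto\mathrm{tr}_Vx(\Frob_v)$.

\begin{lem*}
For $m$ large, each family in Lemma \ref{ss:stacks} contains a point $x$ at which the derived fiber $\mc D_x$ is nonzero.
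\end{lem*}
\begin{proof}
Identify $\La$ with $\mb C$. By L.~Lafforgue \cite{Laf02}, each $x_i$ comes from a cuspidal representation unramified on $U$. Choose $(t_i)$ generic and in the range of absolute convergence of Eisenstein series, and put $x=\bigoplus_ix_i\otimes t_i^{\deg}$. The summands of $x$ are distinct and have no extensions between them, because the ratios $t_i/t_j$ avoid finitely many Frobenius eigenvalues. So $x$ is the only representation with semisimplification $x$.

Eisenstein series embed the corresponding induced representation in the space of automorphic forms, as one sees from the constant term \cite[II.1]{MW}. This representation is spherical on $U$ and has a nonzero Whittaker functional at $Z$. By \ref{ss:rodier}, it has a nonzero $(K_m,\chi^{-1})$-vector for $m$ large. Integrating against this vector gives a nonzero $\mb T$-eigenfunctional on $\Gamma(\LS_U,\mc D)$ with eigenvalue $x$.

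By Chebotarev, finitely many elements of $\mb T$ cut out the point $x$ set-theoretically in the support of $\mc D$. If $\mc D_x=0$, their Koszul complex kills $\mc D$, hence $\Gamma(\LS_U,\mc D)$. This contradicts the existence of the eigenfunctional.
\end{proof}

\subsection{}\label{ss:free}
We can now compute $\mc D$.
\begin{thm*}
For $m$ large, $\mc D|_Y\cong\mc O_Y$ as $\mb T$-modules.
\end{thm*}
\begin{proof}
The object $\mathsf E=\coeff(\mc E_\sigma)$ of $\QCoh(Y)$ is the endomorphism algebra of the $R_\sigma$-module $\mc E_\sigma$. Theorem \ref{ss:multone} gives $\mc E_\sigma\otimes\mathsf E\cong\mc E_\sigma$. Applying $\coeff$ shows that the multiplication $\mathsf E\otimes\mathsf E\to\mathsf E$ is invertible. Applying the kernel \eqref{eq:split} to $\delta$ gives $\mc E_\sigma\otimes\mathsf B\cong\mc E_\sigma$, and hence $\mathsf E\otimes\mathsf B\cong\mathsf E$.

Let $x$ be a $\La$-point of $Y$. If $\mathsf E_x=0$, then the fiber of $\mc E_\sigma$ at $x$ vanishes. By \eqref{eq:split}, so do the fibers of $R_\sigma\Delta$, $\mc E^\flat$ and $\mathsf B$. But $\mathsf E_x$ only depends on $x|_{\ov U}$, which is constant in each family of Lemma \ref{ss:stacks}. So Proposition \ref{ss:trace} and Lemma \ref{ss:nonzero} show that $\mathsf E_x\neq0$ for every semisimple $x$.

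We now use Neeman's classification of smashing localizations \cite[\S3]{Nee}. For an idempotent algebra over a noetherian ring, the primes with zero fiber are stable under specialization, and if there are none, then the unit is invertible. Apply this on the classical truncation of the affine $\wh G$-torsor over $Y$. Restriction to it is conservative, because $\mc O_Y$ is bounded. The set of primes in question is $\wh G$-stable, and every orbit closure contains a semisimple point. So the set is empty, and $\mathsf E=\mc O_Y$. Therefore $\mc D|_Y\cong\mathsf B\cong\mc O_Y$.

Finally, $\mb T$ acts on $\mc D|_Y$ through an algebra map to $\Gamma(Y,\mc O_Y)\cong\Gamma(Y,\mc D)$. The target is discrete, so $S=T$ identifies this map with the Satake map.
\end{proof}

\subsection{}
We conclude by comparing with the local spectral action.
\begin{proof}[Proof of Theorem D]
Take $m$ large. By definition of $c_\psi$, the system of $c_\psi(A)|_{\mf c}$ sends $V$ to $\Hom(W_{\mf c},i_1^*T_VA)$. By \eqref{eq:E}, \eqref{eq:W} and Proposition \ref{ss:drinfeld}, it is weakly isomorphic to the system of $\res_{Z,*}(\mc D|_Y)$, compatibly with $\mb T$. So Lemma \ref{ss:systems}.2), Theorem \ref{ss:free} and Lemma \ref{ss:stacks} give
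\[c_\psi(A)|_{\mf c}\cong\res_{Z,*}(\mc D|_Y)\cong\res_{Z,*}\mc O_Y\cong\res_{Z,*}\omega_Y.\]
Here $\mb T$ acts on the right through functions on $Y$. This is the action in \cite[6.5]{LH}, since in characteristic zero the spectral Hecke algebra at a point of $U$ is the ring of class functions on $\wh G$ \cite[6.9]{LH}.
\end{proof}

\section{A uniform lower bound}\label{s:bound}
In this section, we prove Theorem C. We first bound the stalks of Hecke kernels, then take the trace of Frobenius, and finally pass to the Fargues--Scholze charts. We do not use \S\ref{s:eigen} or \S\ref{s:whit}.

\subsection{}\label{ss:setup}
Let $k\supseteq\ov{\mb F}_q$ be an algebraically closed field, and fix a finite set $x\subseteq U(k)$ of legs. Let $\mf n$ be an effective divisor with support $Z$, and let $\mc B_{\mf n}$ be the stack over $k$ of rank $n$ bundles on $C$ trivialized along $\mf n$. An endomorphism that vanishes along $\mf n$ is nilpotent, so the automorphism group of a point $E$ is connected and unipotent. Write $a(E)$ for its dimension. \textbf{All constants below are independent of the representation $V$ of $\wh G^x$.}

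Fix $w$ in $U(k)\smallsetminus x$. Let $\mc B^{\mathrm{Iw}}$ classify chains $y=(E_j)_{j\in\mb Z}$ in $\mc B_{\mf n}$, where $E_j\subset E_{j+1}$ has colength one at $w$ and $E_{j+n}=E_j(w)$. For a $k$-point $y$, define $a(y)$ as above and put
\[\epsilon_y=y_!\La[a(y)]\in D(\mc B^{\mathrm{Iw}}).\]
Iwahori-equivariant sheaves on the affine flag variety $\mathrm{Fl}$ at $w$ act on $D(\mc B^{\mathrm{Iw}})$ by convolution. This action commutes with the Hecke functors $H_V$ at $x$.

\subsection{}\label{ss:gallery}
Convolution moves every point into a bounded family.
\begin{lem*}
There is a finite type open substack $\mc B_0\subseteq\mc B^{\mathrm{Iw}}$ with the following property. For every $y$, there are $y_0$ in $\mc B_0(k)$ and an Iwahori-equivariant perverse sheaf $\mc P$ on $\mathrm{Fl}$ such that $\epsilon_y\cong\epsilon_{y_0}*\mc P$.
\end{lem*}
\begin{proof}
Write $g$ for the genus of $C$. Suppose that two consecutive Harder--Narasimhan slopes of $E_0$ differ by more than $2g+\deg\mf n$. Let $E'_j\subseteq E_j$ be the subbundles whose generic fiber is the corresponding step of the filtration, and put $E''_j=E_j/E'_j$. Each step of the chain enlarges either $E'$ or $E''$, and both cases occur in each period. So there is a $j$ with $E'_{j-1}\neq E'_j$ and $E''_j\neq E''_{j+1}$.

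Let $\mc K$ be the sheaf of maps of chains $E''_\bullet\to E'_\bullet(-\mf n)$. In a basis adapted to the chains, one sees that $\mc K$ surjects onto the line $\Hom(E''_{j+1}/E''_j,E'_j/E'_{j-1})$. The sheaf $\mc K(-w)$ contains $E_0''^\vee\otimes E'_0(-\mf n-2w)$ with finite colength, so $H^1(\mc K(-w))=0$ by Serre duality. Hence $H^0(\mc K)$ also surjects onto this line.

Consider the projective line of chains that differ from $y$ only in the members $E_{j+n\mb Z}$. The subgroup $1+H^0(\mc K)$ of $\Aut(y)$ acts on $\mb A^1=\mb P^1\smallsetminus\{y\}$ by all translations. So the points of $\mb A^1$ are isomorphic to a single $y'$, and $a(y')=a(y)-1$. Let $s$ be the corresponding simple reflection, with standard and costandard objects $j_{s,!}$ and $j_{s,*}$. Then $\epsilon_y*j_{s,!}$ is the $!$-pushforward of $\La[a(y)+1]$ from $\mb A^1$. Its only nonzero stalk is
\[\Gamma_c(\Aut(y),\La)[a(y)+1]\cong\La[-a(y')]\]
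at $y'$. Thus $\epsilon_y*j_{s,!}\cong\epsilon_{y'}$, or equivalently $\epsilon_y\cong\epsilon_{y'}*j_{s,*}$.

Since $a$ decreases, after some number $r$ of such steps we reach a chain $y_0$ with no large gap, and $a(y)-a(y_0)=r$. The values of $a$ on any one of our projective lines differ by at most $1$. So no gallery from $y$ to $y_0$ in the building at $w$ has fewer than $r$ steps. Our gallery is therefore minimal, and its type is a reduced word. Hence the convolution of the $j_{s,*}$ is a single costandard object, which is perverse. Finally, reindex the chain $y_0$ so that $\deg E_0=0$. This is convolution with an element of length zero, and it puts $y_0$ in a bounded family.
\end{proof}

\subsection{}\label{ss:stalk}
For $E$ and $E'$ in $\mc B_{\mf n}(k)$, write $\Isom_x(E,E')$ for the ind-scheme of isomorphisms away from $x$ that respect the level structures.

\begin{prop*}
There is a constant $c$ such that, for all $E$, $E'$ and $V$, the complex $\Gamma_c(\Isom_x(E,E'),\mc S_V)$ lies in degrees at least $a(E)+a(E')-c$.
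\end{prop*}
\begin{proof}
Lift $E$ to a chain $y$. Then $\Isom_x(E,E')$ maps to the flag variety of $E'$ at $w$, with fibers $\Isom_x(y,y')$. Choosing a flag lowers $a$ by at most $n^2$. So it suffices to bound below
\[\Gamma_c(\Isom_x(y,y'),\mc S_V)[a(y)+a(y')]=\Gamma_c(\mc B^{\mathrm{Iw}},H_V\epsilon_y\otimes\epsilon_{y'}).\]
Apply Lemma \ref{ss:gallery} to $y$ and $y'$, and write $\mc P'^t$ for the pullback of $\mc P'$ under inversion. Our complex becomes
\[\Gamma_c\big(\Isom_{x\cup w}(y_0,y'_0),\mc S_V\boxtimes(\mc P*\mc P'^t)\big)[a(y_0)+a(y'_0)].\]
The shift is bounded, because $y_0$ and $y_0'$ lie in $\mc B_0$.

Put $\nu=n(n-1)/2$. Lusztig proved that the structure constants of the Kazhdan--Lusztig basis of the affine Hecke algebra have degree at most $\nu$ in $q^{1/2}$ \cite[\S7]{Lus}. By the decomposition theorem, the convolution of two simple perverse sheaves on $\mathrm{Fl}$ therefore lies in perverse degrees $[-\nu,\nu]$. By d\'evissage, so does $\mc P*\mc P'^t$.

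Next, $\Isom_{x\cup w}(y_0,y'_0)$ is the fiber over $y'_0$ of the map $\mathrm{Gr}_x\times\mathrm{Fl}\to\mc B^{\mathrm{Iw}}$ that modifies $y_0$. Fix a smooth atlas of $\mc B_0$ of dimension $e$. A point of the atlas is locally cut out by $e$ equations, so pullback to this fiber lowers perverse degrees by at most $e$. Finally, the fiber is ind-affine, since it is closed in the space of pairs of maps in both directions. By Artin vanishing, $\Gamma_c$ on it lies in degrees at least $-\nu-e$.
\end{proof}

\subsection{}\label{ss:shtbound}
Write $K(\mf n)\subseteq LG$ for the principal congruence subgroup, and let $\Sigma\subseteq LG$ be a bounded locally closed subset that is bi-invariant under $K(\mf n)$. Let $\Sht^\Sigma_{\mf n,x}$ classify $E$ in $\mc B_{\mf n}$ with an isomorphism $\phi:E\to{}^\tau E$ over $U\smallsetminus x$ such that the matrix of $\phi^{-1}$ at $Z$ lies in $\Sigma$.

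\begin{thm*}
There is a constant $c$ such that $\Gamma_c(\Sht^\Sigma_{\mf n,x},\mc S_V)$ lies in $D^{\geq-c}(\La)$ for all $V$.
\end{thm*}
\begin{proof}
The fiber of $\Sht^\Sigma_{\mf n,x}\to\mc B_{\mf n}$ over $E$ maps to the variety of modifications $E''$ of $E$ at $Z$ of type $\Sigma$, with fibers $\Isom_x(E'',{}^\tau E)$. As $\Sigma$ is bounded, so is $|a(E'')-a(E)|$. Also $a({}^\tau E)=a(E)$. So by Proposition \ref{ss:stalk}, the stalk at $E$ of the $!$-pushforward of $\mc S_V$ lies in degrees at least $2a(E)-c$, for some constant $c$.

Every finite type open substack of $\mc B_{\mf n}$ is stratified by gerbes over algebraic spaces, on each of which $a$ is constant. Pushing forward along such a gerbe lowers degrees by $2a$, and $\Gamma_c$ on an algebraic space does not lower them. Now take extensions and a filtered colimit.
\end{proof}

\begin{proof}[Proof of Theorem C.1)]
Shrinking $K$ replaces the cohomology with a complex that contains it as a summand. So we may assume that $K$ is principal of level $\mf n$. By Xue's theorem and fusion, every geometric fiber has the same cohomology as the fiber with a single leg at a fixed point, where $V$ is restricted to the diagonal. Apply Theorem \ref{ss:shtbound} with $\Sigma=K(\mf n)$.
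\end{proof}

\subsection{}\label{ss:orbit}
To treat other Newton strata, we choose $\Sigma$ as follows. Let $b$ in $LG(\ov{\mb F}_q)$ represent a point of $\Bun_Z$. On the isocrystal with Frobenius $b\tau$, choose a norm for which the slope decomposition is orthogonal and $b\tau$ scales each isoclinic summand by a constant. For small $\varepsilon>0$, put
\[K=\{g\in LG:|g-1|\leq\varepsilon\},\qquad K_b=K\cap G_b(F_Z),\qquad\Sigma=Kb\,\tau(K).\]
The groups $K_b$ form a neighborhood basis of $1$ in $G_b(F_Z)$.

\begin{lem*}
After perfection, the map $K\to\Sigma$ given by $g\mapsto g^{-1}b\,\tau(g)$ is a pro-\'etale $K_b$-torsor.
\end{lem*}
\begin{proof}
Over a perfect ring, the automorphism sheaf of the isocrystal is $\underline{G_b(F_Z)}$. So we only need surjectivity in the pro-\'etale topology. Put $\tau_b(g)=b\,\tau(g)b^{-1}$. After a first conjugation, it suffices to solve $g^{-1}\tau_b(g)=1+\kappa$ for $|\kappa|\leq\varepsilon$.

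Consider the linear equation $\tau_b(\xi)-\xi=\kappa$ on each block of the slope decomposition. Where $\tau_b$ contracts, take $\xi=-\sum_{j\geq0}\tau_b^j\kappa$. Where it expands, take $\xi=\sum_{j\geq1}\tau_b^{-j}\kappa$. Where it is an isometry, use Lang's theorem. In each case, $\xi$ and $\tau_b(\xi)$ have norm at most $\varepsilon$. So conjugating by $1+\xi$ replaces $\kappa$ with an error of norm at most $\varepsilon^2$, and iterating converges.
\end{proof}

Choose $\mf n$ with $K(\mf n)\subseteq K$. Let $\mc I$ be the perfect stack of bundles on $U$ with an isomorphism $\phi:E\to{}^\tau E$ away from $x$ and a $K_b$-orbit of isomorphisms between the isocrystal at $Z$ and $b$. By the lemma and Beauville--Laszlo gluing, the perfection of $\Sht^\Sigma_{\mf n,x}$ is a bundle over $\mc I$ whose fiber is the affine space $K/K(\mf n)$. So Theorem \ref{ss:shtbound} also bounds $\Gamma_c(\mc I,\mc S_V)$ below, uniformly in $V$.

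\subsection{}
Write $f:\mc M_{b,K_b}\to\Bun_Z$ for the Fargues--Scholze chart at $b$ with level $K_b$ \cite[V.3]{FS}. We use two facts about it.
\begin{enumerate}[a)]
\item The objects $f_!\La$ are compact generators, and $\Gamma_c(\mc M_{b,K_b},f^*-)=\Hom(\mb D_{\mathrm{BZ}}f_!\La,-)$. Here Bernstein--Zelevinsky duality $\mb D_{\mathrm{BZ}}$ is an anti-autoequivalence of the compact objects. See \cite[V.4, V.5]{FS} and \cite[Theorem 3.1]{Sch}.
\item The stack $\mc M_{b,K_b}$ classifies meromorphic bundles with a $K_b$-orbit of isomorphisms between the generic isocrystal and $b$ \cite[Theorem 1.1]{GIZ}. Locally in the v-topology, a meromorphic bundle is a bundle on the open disk at $z$ with a Frobenius structure that is meromorphic at the origin, taken up to isogeny.
\end{enumerate}

\begin{proof}[Proof of Theorem C.2)]
The objects $B$ for which the claim holds form a thick subcategory. So by a), it suffices to bound $\Gamma_c(\mc M_{b,K_b},f^*T_VA)$.

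Identify the completed algebraic closures of the $F_z$ with a single field $k$ over $\ov{\mb F}_q$, and let $x_z$ in $U(k)$ be the resulting points. By base change, our complex is the $\ell$-adic realization of the compactly supported cohomology of $\mc S_V$ on
\[\Bun_{G,U}\times_{\Bun_Z}\mathrm{Hck}_x\times_{\Bun_Z}\mc M_{b,K_b}\]
over $\Spa k$, where $\mathrm{Hck}_x$ is the Hecke stack at $x=(x_z)_z$.

We claim that this fiber product is $\mc I^\Diamond$. By b), a point over $\Spa(R,R^+)$ consists of a Frobenius-equivariant bundle on $U^{\mathrm{an}}_R$, a modification along the Frobenius orbit of $x_z$ of its restriction to each punctured disk, and a meromorphic structure with level on the result. Locally in the v-topology, choose a lattice at the origin. As in the proof of \cite[Theorem D]{LH}, glue by using the modified bundle along the half of each orbit that converges to $z$, and the original bundle elsewhere. We get a bundle on $C^{\mathrm{an}}_R$ whose Frobenius structure is invertible away from $x\cup Z$ and meromorphic there. By GAGA \cite[Theorem H]{LH}, it is algebraic. Forgetting the lattice gives a point of $\mc I(R)$. Analytification and continuation by Frobenius give the inverse construction.

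This identification matches the modifications at $x$, and hence the Satake sheaves. On analytifications of varieties, $\ell$-adic realization commutes with $\Gamma_c$ \cite[B.6--B.11]{LH}, and this extends to Deligne--Mumford stacks by \'etale descent, as in \cite[5.5]{LH}. So our complex is $\Gamma_c(\mc I,\mc S_V)$, which we bounded in \ref{ss:orbit}.
\end{proof}

\section{From quasicoherent to ind-coherent sheaves}\label{s:end}
In this section, we combine Theorem C and Theorem D. Recall that the functor $\Psi:\IndCoh\to\QCoh$ is $t$-exact and is an equivalence on bounded below objects \cite[6.3]{LH}.

\subsection{}\label{ss:lci}
On a complete intersection, a lower bound detects the kernel of $\Psi$.
\begin{lem*}
Let $R$ be a local complete intersection of finite type over $\La$. Let $\mc G$ be a coherent complex over $R$, and let $\mc K$ in $\IndCoh(R)$ satisfy $\Psi(\mc K)=0$. If $\Hom_R(\mc G,\mc K)$ is bounded below, then it vanishes.
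\end{lem*}
\begin{proof}
The claim is local, so choose a regular closed embedding $i$ of $\Spec R$ into a smooth affine scheme, cut out by $r$ equations. Then $i^*i_*\mc G$ is perfect, so $\Hom_R(i^*i_*\mc G,\mc K)=0$. By the Koszul resolution, the fiber $\mc G'$ of $i^*i_*\mc G\to\mc G$ is a finite extension of copies of $\mc G[j]$ with $1\leq j\leq r$. So if $\Hom_R(\mc G,\mc K)$ lies in degrees at least $d$, then
\[\Hom_R(\mc G,\mc K)\cong\Hom_R(\mc G',\mc K)[-1]\]
lies in degrees at least $d+2$. Now iterate.
\end{proof}

\subsection{}
We can now prove the main theorem.
\begin{proof}[Proof of Theorem A]
Fix a component $\mf c=\Spec R/\wh G^Z$, so that $R$ is a local complete intersection \cite[Theorem VIII.1.3]{FS}. Put $\mc N=\mb L_\psi(A)|_{\mf c}$. The functors $\Psi\circ\mb L_\psi$ and $c_\psi$ agree on compact objects and preserve colimits, so they agree. The map $X_{\mf c}\to\mf c$ is affine and $X_{\mf c}$ is quasismooth, so $\res_{Z,*}\omega_{X_{\mf c}}$ is bounded. For $r$ large, Theorem D therefore gives a triangle of $\mb T$-modules
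\[\mc K\to\mc N\to\tau^{\geq-r}\mc N\cong\res_{Z,*}\omega_{X_{\mf c}},\qquad\Psi(\mc K)=0.\]
It remains to prove that $\mc K=0$.

Let $\mc G$ be a coherent complex on $\mf c$. By the local conjecture, $\mc G=\mb L_\psi(B)$ for a compact object $B$. The functor $\mb L_\psi$ carries $T_V$ to $V\otimes-$, so
\[\big(V\otimes\Hom_R(\mc G,\mc N)\big)^{\wh G^Z}=\Hom(B,T_VA).\]
By Theorem C.2), this is bounded below uniformly in $V$. Hence $\Hom_R(\mc G,\mc N)$ is bounded below. So is $\Hom_R(\mc G,\tau^{\geq-r}\mc N)$, and therefore so is $\Hom_R(\mc G,\mc K)$. By Lemma \ref{ss:lci}, the latter vanishes. Coherent complexes generate $\IndCoh(\mf c)$, so $\mc K=0$.
\end{proof}

\end{document}
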